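\documentclass[11pt,british]{article}
\usepackage[T1]{fontenc}
\usepackage{babel,enumitem,amsmath,amsthm,amssymb,geometry}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{A\arabic{ass}}
\newtheorem*{assG}{Assumption G}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\post}{\Pi(\cdot|Z^{(n)})}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\KL}{\operatorname{KL}}

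\title{Polynomial time posterior sampling from a cold start,\\ and a sharp smoothness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study sampling from non-log-concave posterior distributions in general high-dimensional statistical models. Existing polynomial time guarantees need an initialiser near the ground truth, which is either postulated or constructed model by model. We remove this requirement. If the smoothness of the parameter exceeds a threshold determined by the ill-posedness and the nonlinearity of the model, then one algorithm, using only the log-likelihood and its first two derivatives, samples from the posterior with a number of evaluations that is sublinear in the sample size and logarithmic in the precision. Below the threshold, exponentially many evaluations can be necessary even if the truth is known. Applications include generalised linear models, density estimation, the non-Abelian X-ray transform, and Darcy's problem, for which the required Sobolev regularity drops from $21$ to $4$.
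\end{abstract}

\section{Introduction}

Bayesian inference in a high-dimensional model requires an algorithm that can explore the posterior density
\begin{equation}\label{eq:post}
\pi(\theta|Z^{(n)})\propto e^{\ell_n(\theta)}\pi(\theta),\qquad\theta\in\R^p .
\end{equation}
Here $\ell_n$ is the log-likelihood of $n$ observations $Z^{(n)}$ generated by a ground truth $\theta_0$, $\pi$ is a prior density, and $p$ grows like a power of $n$. In nonlinear inverse problems, and in generalised linear models (GLMs) with non-canonical links, $\ell_n$ is not concave. Local Markov chains started far from $\theta_0$ can then need exponential time, even if the posterior is unimodal \citep{BMNW}.

Nickl and Wang \citep{NW} showed for a Schr\"odinger model that the posterior concentrates on a small Euclidean ball on which $\ell_n$ is strongly concave. They deduced that a Langevin algorithm started in this ball has polynomial cost. Bohr and Nickl \citep{BN} extended the argument to general forward maps, and Altmeyer \citep{Alt}, whose setting we adopt, extended it to general likelihoods. See also the monograph \citep{Nickl}, and \citep{CN,WCC} for recent work on further PDE models and on constrained posteriors.

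These general theorems have two restrictions. First, they assume an initialiser within distance $p^{-w}$ of the truth, for some model dependent $w>0$. Initialisers have been built from the special structure of the Schr\"odinger model \citep{NW}, of GLMs \citep{Alt} and, recently, of Darcy's problem with Gaussian noise \citep{Wang}. For the non-Abelian X-ray transform the question was left open in \citep{BN}. Second, the ball has to be large enough to carry the posterior, and this forces $\theta_0$ to be very smooth. In Darcy's problem, \citep{Alt} needs Sobolev regularity $21$. The sampling theorem of \citep{Nickl}, to which \citep{Wang} supplies the initialiser, needs $22$.

In this work we remove the first restriction and determine how far the second can be relaxed. We use three indices: the smoothness $\alpha$ of the truth and the prior, the degree of ill-posedness $\kappa$ of the Fisher information at $\theta_0$, and the smoothness $s$ needed to control second derivatives of the likelihood. The only global information required about the inverse problem is identifiability. Our main result, Theorem~\ref{thm:main}, states that for
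\[
\alpha>\kappa+s
\]
the posterior can be sampled to precision $\varepsilon$, in total variation and Wasserstein distance, with no initialiser and with $O(n^{1/(2\alpha+1)}\log(n/\varepsilon))$ evaluations of $\ell_n$ and its derivatives. For larger $\alpha$ the number falls to $O(\log(n/\varepsilon))$. The corresponding bounds in \citep[Theorems 2.9, 3.7 and 3.10]{Alt} are polynomial in $1/\varepsilon$ and begin after initialisation. Theorem~\ref{thm:lower} shows that the threshold is sharp for the class of models considered: if $\alpha<\kappa+s$, then exponentially many evaluations can be necessary, even for an algorithm that is given $\theta_0$.

The proof replaces the Euclidean ball by a family of ellipsoids, defined by the Fisher information plus $\lambda^2$ times the prior's quadratic form. On each ellipsoid the penalised log-likelihood is almost quadratic, and the ellipsoid at scale $\lambda/2$ is large enough to contain an estimator computed at scale $\lambda$. A search in \emph{bounded} dimension therefore starts a sequence of $O(\log n)$ Newton steps that ends in the bulk of the posterior. There, after a linear change of variables, the condition number tends to one.

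Several ingredients are known. Newton steps with a decreasing penalty go back to Bakushinskii \citep{Bak}; see also \citep{Ram}. In deterministic inverse problems, H\"older stability with exponent at least $1/2$ and multilevel schemes are used in \citep{dHQS1,dHQS2}, and lattice searches for a starting point in finite dimension in \citep{AS}. Localisation in a penalised Fisher norm is central to the analysis of Laplace approximations in \citep{Spo}. The cut-off surrogate is adapted from \citep{NW}, and the Markov chain is the proximal sampler of \citep{LST,CCSW}. Our contribution is a curvature estimate that holds at all scales simultaneously, the resulting guarantee from a cold start, and the matching lower bound.

We treat the rescaled Gaussian prior used in all applications in \citep{Alt}, but not the more general log-concave priors allowed in its abstract theorems. Our algorithm is not a plain Langevin chain, and its constants, notably the size of the initial search, may be very large. As in the earlier sampling results, cost is measured in evaluations of the likelihood, so the cost of a PDE solver is not included.

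Section~\ref{sec:general} contains the algorithm and the upper and lower bounds. Section~\ref{sec:appl} verifies the assumptions in concrete models, and Section~\ref{sec:proofs} collects the longer proofs.

For $t\in\R$ let $h^t$ be the space of sequences with $\norm{\theta}_t^2=\sum_kk^{2t}\theta_k^2<\infty$, and put $\norm{\cdot}=\norm{\cdot}_0$. We identify $\R^p$ with the sequences supported on the first $p$ coordinates. Derivatives in $\theta$ are written $D,D^2,D^3$, or $\nabla,\nabla^2$ when restricted to $\R^p$. We write $\cL(\vartheta)$ for the law of $\vartheta$, and $\TV$, $W_2$, $\KL$ for the total variation distance, the Euclidean Wasserstein distance and the Kullback--Leibler divergence.

\section{General sampling guarantees}\label{sec:general}

Fix $\alpha>1/2$, $0\le s\le\beta<\alpha$ and $\kappa\ge0$. Let $\Pb_\theta$, $\theta\in h^\beta$, be probability measures with positive, jointly measurable densities $p_\theta(z)=e^{\ell(\theta,z)}$ with respect to a measure $\nu$. We observe independent $Z_1,\dots,Z_n$ with law $\Pb_{\theta_0}$, set $\ell_n(\theta)=\sum_i\ell(\theta,Z_i)$, and usually omit the argument $z$. Put
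\[
N=n^{1/(2\alpha+1)},\qquad\delta=N^{-\alpha},\qquad\text{so that }n\delta^2=N .
\]
The prior $\Pi$ on $\R^p$ has density proportional to $\exp(-N\norm{\theta}_\alpha^2/2)$. In terms of the penalised criteria
\[
F_\lambda(\theta)=-\frac1n\ell_n(\theta)+\frac{\lambda^2}{2}\norm{\theta}_\alpha^2,\qquad\lambda>0,
\]
the posterior density \eqref{eq:post} is proportional to $e^{-nF_\delta}$.

\subsection{Curvature from the likelihood and the prior}

The following computation explains the form of our assumptions.

\begin{example}
In Gaussian regression $Y_i=\G(\theta)(X_i)+\varepsilon_i$,
\[
\E D^2F_\lambda(\theta)[h,h]=\norm{D\G(\theta)h}_{L^2}^2+\lambda^2\norm{h}_\alpha^2+\langle\G(\theta)-\G(\theta_0),D^2\G(\theta)[h,h]\rangle_{L^2}.
\]
Suppose that $\norm{D\G(\theta)h}_{L^2}\ge\norm{h}_{-\kappa}$, that $\norm{D^2\G(\theta)[h,h]}_{L^2}\le\norm h\norm h_s$, and that the residual $\G(\theta)-\G(\theta_0)$ has norm $\lambda$. For a unit vector $h$ at frequency $k$, the first two terms add up to at least $k^{-2\kappa}+\lambda^2k^{2\alpha}\ge2\lambda k^{\alpha-\kappa}$. The third is at most $\lambda k^s$ in absolute value. So neither the likelihood nor the prior has to dominate the nonlinearity alone, and their sum does so at high frequencies when $\alpha>\kappa+s$.
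\end{example}

\subsection{Main assumptions}

The first three assumptions concern a single observation and involve neither $n$ nor $p$.

\begin{ass}[regularity]\label{A1}
For each $z$ the map $\theta\mapsto\ell(\theta,z)$ is $C^3$ on $h^\beta$. For each $M$ there are a constant $C_M$ and a function $W_M(z)$ such that for all $\norm\theta_\beta,\norm{\theta'}_\beta\le M$ and $h\in h^\beta$:
\begin{enumerate}[label=(\roman*)]
\item the multilinear forms $D^j\ell(\theta,z)$ on $h^\beta$, $j=1,2,3$, have norm at most $W_M(z)$, and $\E_\theta e^{W_M/C_M}\le2$;
\item $\E_{\theta'}(D\ell(\theta)h)^2\le C_M\norm h^2$ and $\E_{\theta'}[(D\ell(\theta)h)^4+(D^2\ell(\theta)[h,h])^2]\le C_M\norm h^2\norm h_s^2$.
\end{enumerate}
\end{ass}

Define the Fisher norm by $\norm h_I^2=\E_{\theta_0}(D\ell(\theta_0)h)^2$, and write $d_H(\theta)=\norm{\sqrt{p_\theta}-\sqrt{p_{\theta_0}}}_{L^2(\nu)}$ for the Hellinger distance to the truth.

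\begin{ass}[Fisher information]\label{A2}
$\norm h\le C_0\norm h_I^{\alpha/(\alpha+\kappa)}\norm h_\alpha^{\kappa/(\alpha+\kappa)}$ for all $h\in h^\alpha$.
\end{ass}

\begin{ass}[identifiability]\label{A3}
There is a positive function $\iota$ such that $d_H(\theta)\ge\iota(M,t)$ whenever $M,t>0$, $\norm\theta_\alpha\le M$ and $\norm{\theta-\theta_0}\ge t$.
\end{ass}

\begin{ass}[dimension and bias]\label{A4}
With $\theta_*$ the projection of $\theta_0$ onto $\R^p$, we have $\norm{\theta_0}_\alpha\le c_0$, $p\le c_0N$ and $\norm{\theta_0-\theta_*}\le c_0\delta$.
\end{ass}

For $p=\lceil N\rceil$, Assumption~\ref{A4} holds for every $\theta_0\in h^\alpha$ with a suitable $c_0$. Balls of $h^\alpha$ are compact in $h^0$, and under Assumption~\ref{A1} $d_H$ is $\norm\cdot$-Lipschitz on them (Lemma~\ref{lem:pop}(i)). So Assumption~\ref{A3} holds as soon as $\Pb_\theta\ne\Pb_{\theta_0}$ for all $\theta\in h^\alpha\setminus\{\theta_0\}$.

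\begin{rem}[relation to local curvature]
The results of \citep{NW,BN,Alt} rest on bounds of the type $\norm h_I^2\ge cq^{-\kappa_3}\norm h^2$ for $h\in\R^q$. If such a bound holds for all $q$, then projecting onto $\R^q$ and using Assumption~\ref{A1}(ii) gives $\norm h\le Cq^{\kappa_3/2}(\norm h_I+q^{-\alpha}\norm h_\alpha)$ for $h\in h^\alpha$. For $\alpha>\kappa_3$, the choice $q=\lceil(\norm h_\alpha/\norm h_I)^{1/\alpha}\rceil$ yields Assumption~\ref{A2} with $\kappa=\alpha\kappa_3/(2\alpha-\kappa_3)\le\kappa_3$.
\end{rem}

\emph{Until the end of Section~\ref{sec:sampling} we grant Assumptions \ref{A1}--\ref{A4} and $\alpha>\kappa+s$.} Constants $c,C,m_0,n_0$ depend only on $\alpha,\beta,\kappa,s,c_0,C_0,(C_M),\iota$ and a fixed cut-off function, and always $n\ge n_0$. Set
\[
\rho=\frac{\alpha-\max(\kappa+s,\beta)}{\alpha+\kappa}>0,\qquad|h|_\lambda^2=\norm h_I^2+\lambda^2\norm h_\alpha^2 .
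\]
The Hilbert norms $|\cdot|_\lambda$ increase with $\lambda$. They depend on $\theta_0$ and are used only in the analysis. Since $\norm h_I\le C\norm h$, we have
\begin{equation}\label{eq:bias}
|\theta_*-\theta_0|_\lambda\le C\lambda,\qquad\lambda\ge\delta .
\end{equation}

\begin{lem}\label{lem:interp}
For $0<\lambda\le1$ and $h\in h^\alpha$,
\[
\norm h\le C\lambda^{-\kappa/(\alpha+\kappa)}|h|_\lambda,\qquad\norm h\norm h_s\le C\lambda^{\rho-1}|h|_\lambda^2,\qquad\norm h_\beta\le C\lambda^{\rho-1}|h|_\lambda .
\]
\end{lem}

\begin{proof}
The first bound follows from Assumption~\ref{A2} and $\norm h_\alpha\le|h|_\lambda/\lambda$. With $\norm h_t\le\norm h^{1-t/\alpha}\norm h_\alpha^{t/\alpha}$ it gives $\norm h_t\le C\lambda^{-(\kappa+t)/(\alpha+\kappa)}|h|_\lambda$ for $0\le t\le\alpha$. Finally, both $(2\kappa+s)/(\alpha+\kappa)$ and $(\kappa+\beta)/(\alpha+\kappa)$ are at most $1-\rho$.
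\end{proof}

\subsection{Construction of an initialiser}

Choose an integer $m$, put $\lambda_0=m^{-\alpha}$, and let
\[
\Gamma_m=\{\theta\in\R^p:\ \theta_k\in m^{-\alpha-1/2}\mathbb Z\cap[-m,m]\text{ for }k\le m,\ \theta_k=0\text{ for }k>m\}.
\]
This set has at most $(3m^{\alpha+2})^m$ points, whatever $n$ and $p$ are. Let $\theta^{(0)}$ minimise $F_{\lambda_0}$ over $\Gamma_m$. With $\lambda_j=\max(2^{-j}\lambda_0,\delta)$ and $J=\lceil\log_2(\lambda_0/\delta)\rceil$, take one Newton step at each scale:
\begin{equation}\label{eq:newton}
\theta^{(j)}=\theta^{(j-1)}-[\nabla^2F_{\lambda_j}(\theta^{(j-1)})]^{-1}\nabla F_{\lambda_j}(\theta^{(j-1)}),\qquad j=1,\dots,J .
\end{equation}
The initialiser is $\hat\theta=\theta^{(J)}$. All the statistical information we need is contained in the next result, which is proved in Section~\ref{sec:proofevent}.

\begin{prop}\label{prop:event}
Let $c_0\le m\le\log n$. There is an event $\cE$ with $\Pb_{\theta_0}^n(\cE)\ge1-Ce^{-N}$ on which the following holds, with constants independent of $m$.
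\begin{enumerate}[label=(\roman*)]
\item For all $\lambda\in[\delta,1]$ and $\theta,h\in\R^p+\R\theta_0$ such that $w:=\lambda^{\rho-1}|\theta-\theta_0|_\lambda\le1$,
\[
\bigl|D^2F_\lambda(\theta)[h,h]-|h|_\lambda^2\bigr|\le C(w+\delta^\rho\log n)|h|_\lambda^2 .
\]
\item $|DF_\lambda(\theta_*)h|\le C_1\lambda|h|_\lambda$ for all $\lambda\in[\delta,1]$ and $h\in\R^p$.
\item $|\theta^{(0)}-\theta_*|_{\lambda_0}\le C\lambda_0$.
\item $\int_{|\theta-\theta_0|_\delta>(\delta\log n)/2}(1+\norm\theta^2)\,\pi(\theta|Z^{(n)})\,d\theta\le e^{-4N}$.
\end{enumerate}
\end{prop}

By (i), $F_\lambda$ is nearly quadratic on an ellipsoid of radius of order $\lambda^{1-\rho}$, whereas the statistical error at scale $\lambda$ is of order $\lambda$. This gap allows us to pass from one scale to the next.

\begin{thm}\label{thm:init}
If $m_0\le m\le\log n$, then on $\cE$ the iteration \eqref{eq:newton} is well defined and
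\[
|\hat\theta-\theta_0|_\delta\le C\delta,\qquad\norm{\hat\theta-\theta_0}\le C\delta^{\alpha/(\alpha+\kappa)} .
\]
\end{thm}

\begin{proof}
Choose $R\ge3C_1$ larger than the constant in Proposition~\ref{prop:event}(iii). We show by induction that $|\theta^{(j)}-\theta_*|_{\lambda_j}\le R\lambda_j$. Suppose this holds for $j-1$, and write $\lambda=\lambda_j$, $e=\theta^{(j-1)}-\theta_*$. Then $|e|_\lambda\le R\lambda_{j-1}\le2R\lambda$. By \eqref{eq:bias}, $w\le(2R+C)m^{-\alpha\rho}$ on the segment from $\theta_*$ to $\theta^{(j-1)}$. For large $m_0,n_0$, the error in Proposition~\ref{prop:event}(i) is therefore at most $|h|_\lambda^2/9$ along this segment.

Represent derivatives in the inner product of $|\cdot|_\lambda$ on $\R^p$; the Newton step does not depend on this choice. Let $B$ be the Hessian of $F_\lambda$ at $\theta^{(j-1)}$, $\bar B$ its average over the segment, and $v$ the gradient at $\theta_*$. Both $B$ and $\bar B$ are within $1/9$ of the identity in operator norm, and $|v|_\lambda\le C_1\lambda$. The gradient at $\theta^{(j-1)}$ is $v+\bar Be$, so
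\[
|\theta^{(j)}-\theta_*|_\lambda=|B^{-1}((B-\bar B)e-v)|_\lambda\le\tfrac98\bigl(\tfrac29\cdot2R\lambda+C_1\lambda\bigr)\le R\lambda .
\]
Since $\lambda_J=\delta$, the claims follow from \eqref{eq:bias} and Lemma~\ref{lem:interp}.
\end{proof}

In particular, $\hat\theta$ meets the requirement $\norm{\hat\theta-\theta_*}\le p^{-w}/8$ of the warm start theory whenever $\alpha^2/(\alpha+\kappa)>w$ and $n$ is large. We do not need that theory below.

\subsection{Log-concave approximation of the posterior}

Let $\Lambda=n\nabla^2F_\delta(\hat\theta)$, let $S$ be a matrix with $S^\top\Lambda S=I$ (for instance from a Cholesky factorisation), and define
\[
T(x)=\hat\theta+Sx,\qquad U(x)=nF_\delta(T(x)),\qquad Q(x)=U(0)+\nabla U(0)^\top x+\norm x^2/2 .
\]
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
r=\sqrt N\log n,\qquad\omega=\delta^\rho(\log n)^2,\qquad\tilde U(x)=Q(x)+\chi(\norm x/r)(U(x)-Q(x)).
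\]
We may assume $\omega\le\min(1/4,n^{-c})$. Let $\tilde\mu$ have density proportional to $e^{-\tilde U}$. The surrogate posterior $\tilde\Pi$ is its image under $T$. No convex correction term as in \citep{NW,Alt} is required.

\begin{thm}\label{thm:surrogate}
If $m_0\le m\le\log n$, then on $\cE$ the matrix $\Lambda$ is positive definite, and
\begin{enumerate}[label=(\roman*)]
\item $(1-\omega)I\preceq\nabla^2\tilde U\preceq(1+\omega)I$ on $\R^p$, $\norm{\nabla\tilde U(0)}\le C\sqrt N$ and $\int\norm x^2d\tilde\mu\le CN$;
\item $\TV(\tilde\Pi,\post)$ and $W_2(\tilde\Pi,\post)$ are at most $e^{-N}/2$.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{prop:event}(i) and Theorem~\ref{thm:init} show $h^\top\Lambda h/(n|h|_\delta^2)\in[1/2,2]$ for $h\ne0$. Hence
\begin{equation}\label{eq:T}
\frac{\norm x}{\sqrt{2n}}\le|Sx|_\delta\le\sqrt{\frac2n}\,\norm x,\qquad\norm{Sx}\le\frac{|Sx|_\delta}\delta\le\sqrt{\frac2N}\,\norm x\le\norm x .
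\end{equation}
For $\norm x\le2r$ we get $|T(x)-\theta_0|_\delta\le C\delta\log n$. Applying Proposition~\ref{prop:event}(i) at $T(x)$ and at $\hat\theta$ gives $\norm{\nabla^2U(x)-I}_{\rm op}\le\omega':=C\delta^\rho\log n$. The function $U-Q$ and its gradient vanish at $0$, so on this ball they are bounded by $2\omega'r^2$ and $2\omega'r$. The $j$th derivative of $\chi(\norm\cdot/r)$ has norm at most $Cr^{-j}$, $j=1,2$. The product rule yields $\norm{\nabla^2\tilde U-I}_{\rm op}\le C\omega'\le\omega$ on $\R^p$.

Integrating the Hessian from $\theta_*$ to $\hat\theta$ and using Proposition~\ref{prop:event}(ii) gives $|DF_\delta(\hat\theta)h|\le C\delta|h|_\delta$. By \eqref{eq:T}, $\norm{\nabla\tilde U(0)}\le C\sqrt N$. Integration by parts shows
\[
p=\int x^\top\nabla\tilde U\,d\tilde\mu\ge\int\bigl(\tfrac34\norm x^2-C\sqrt N\norm x\bigr)d\tilde\mu,
\]
which completes the proof of (i).

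By the Bakry--\'Emery criterion, $\tilde\mu$ satisfies a log-Sobolev inequality with constant $3/4$. Hence $\tilde\mu(\norm x>C\sqrt N+t)\le e^{-3t^2/8}$ for $t\geq0$ \citep[Chapter 5]{BGL}, and $\int_{\norm x>r}(1+\norm x^2)d\tilde\mu\le e^{-4N}$. Let $\mathcal B=T(\{\norm x\le r\})$. Outside $\mathcal B$ we have $|\theta-\theta_0|_\delta>(\delta\log n)/2$, by \eqref{eq:T} and Theorem~\ref{thm:init}. With Proposition~\ref{prop:event}(iv) and $\norm{\hat\theta}\le C$ we obtain
\[
\int_{\mathcal B^c}(1+\norm{\theta-\hat\theta}^2)\,d(\tilde\Pi+\post)\le Ce^{-4N}.
\]
On $\mathcal B$ the two measures are proportional, so $|\tilde\Pi-\post|(\mathcal B)\le Ce^{-4N}$, and there $\norm{\theta-\hat\theta}^2\le2(\log n)^2$. This bounds the total variation distance. By \citep[Theorem 6.15]{Vil},
\[
W_2^2(\tilde\Pi,\post)\le2\int\norm{\theta-\hat\theta}^2\,d|\tilde\Pi-\post|\le C(\log n)^2e^{-4N}.\qedhere
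\]
\end{proof}

\subsection{Sampling guarantees from a cold start}\label{sec:sampling}

We apply the proximal sampler \citep{LST,CCSW} to $\tilde\mu$, with step size $\gamma=1/(1+\omega p)$. Start from $x_0\sim N(0,I)$. Given $x_k$, draw $y_k\sim N(x_k,\gamma I)$, and then draw $x_{k+1}$ from the density proportional to $e^{-g}$, where
\[
g(x)=\tilde U(x)+\norm{x-y_k}^2/(2\gamma).
\]
The second draw is made exactly, as follows. Put $b=1+1/\gamma$. Starting from $z=y_k$, iterate $z\leftarrow z-\nabla g(z)/b$ until $\norm{\nabla g(z)}\le1$, and set
\[
g_\pm(x)=g(z)+\nabla g(z)^\top(x-z)+(b\pm\omega)\norm{x-z}^2/2 .
\]
Propose $x$ from the Gaussian density proportional to $e^{-g_-}$, accept it with probability $e^{g_-(x)-g(x)}$, and repeat until acceptance. The output after $k$ steps is $\vartheta_k=T(x_k)$. Laws $\cL(\cdot)$ and expectations $\mathbf E$ refer to the randomness of the algorithm, conditionally on the data.

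\begin{thm}\label{thm:main}
Grant Assumptions \ref{A1}--\ref{A4} and let $\alpha>\kappa+s$. There are constants $m_0,n_0,C$ such that for $n\ge n_0$ and $m_0\le m\le\log n$ the following holds on an event of $\Pb_{\theta_0}^n$-probability at least $1-Ce^{-N}$.
\begin{enumerate}[label=(\roman*)]
\item For every $\varepsilon\in[e^{-N},1/2]$ and every $k\ge C(1+\omega p)\log(n/\varepsilon)$,
\[
\TV(\cL(\vartheta_k),\post)\le\varepsilon,\qquad W_2(\cL(\vartheta_k),\post)\le\varepsilon .
\]
\item Computing $\vartheta_k$, $k\geq1$, takes at most $(3m^{\alpha+2})^m$ evaluations of $\ell_n$ on $\Gamma_m$, at most $C\log n$ evaluations of $(\nabla\ell_n,\nabla^2\ell_n)$, and in expectation at most $Ck$ further evaluations of $(\ell_n,\nabla\ell_n)$. The accompanying linear algebra takes $O(p^3\log n+kp^2)$ operations in expectation.
\end{enumerate}
\end{thm}

\begin{proof}
We work on $\cE$. By Theorem~\ref{thm:surrogate}(i), $(b-\omega)I\preceq\nabla^2g\preceq(b+\omega)I$, so $g_-\le g\le g_+$. The rejection step therefore has the stated law. Since $b-\omega\ge1+\omega p$ and $\norm{\nabla g(z)}\le1$, its acceptance probability is at least
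\begin{equation}\label{eq:accept}
\frac{\int e^{-g_+}}{\int e^{-g_-}}\ge\Bigl(\frac{b-\omega}{b+\omega}\Bigr)^{p/2}e^{-1/2}\ge\exp\Bigl(-\frac{\omega p}{b-\omega}-\frac12\Bigr)\ge e^{-3/2}.
\end{equation}

Theorem 3 of \citep{CCSW} states that if the target satisfies a log-Sobolev inequality with constant $a$, then $k$ steps of the proximal sampler reduce the Kullback--Leibler divergence to it by a factor $(1+a\gamma)^{-2k}$. Here $a=3/4$, and the log-Sobolev inequality also gives
\[
\KL(\cL(x_0)|\tilde\mu)\le\tfrac23\mathbf E\norm{\nabla\tilde U(x_0)-x_0}^2\le\tfrac43(\norm{\nabla\tilde U(0)}^2+\omega^2p)\le CN .
\]
By the inequalities of Pinsker and Talagrand,
\begin{equation}\label{eq:contract}
\TV^2(\cL(x_k),\tilde\mu)+W_2^2(\cL(x_k),\tilde\mu)\le CN(1+3\gamma/4)^{-2k}.
\end{equation}
For $k$ as in (i) the right-hand side is at most $\varepsilon^2/4$. The map $T$ is $1$-Lipschitz by \eqref{eq:T}, so (i) follows from Theorem~\ref{thm:surrogate}(ii).

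For (ii), note that $J\le C\log n$, and that one evaluation of $(\tilde U,\nabla\tilde U)$ needs one of $(\ell_n,\nabla\ell_n)$. By \eqref{eq:accept} the expected number of proposals per step is bounded. From \eqref{eq:contract} and Theorem~\ref{thm:surrogate}(i),
\begin{equation}\label{eq:moment}
\sup_k\mathbf E(\norm{x_k}^2+\norm{y_k}^2)\le CN,
\end{equation}
and so $\mathbf E\norm{\nabla g(y_k)}=\mathbf E\norm{\nabla\tilde U(y_k)}\le C\sqrt N$. Each gradient step multiplies $\norm{\nabla g(z)}$ by at most $\omega/b\le n^{-c}$. By Jensen's inequality, the expected number of gradient steps per draw is at most $1+\log(1+C\sqrt N)/(c\log n)\le C$.
\end{proof}

For $m=m_0$ the search has constant size. The choice $m=\lceil(\log\log n)^{1/2}\rceil$ requires no knowledge of $m_0$, and for large $n$ it gives $|\Gamma_m|\le\log n$. In either case the algorithm uses only $\alpha$ and $\rho$, and the expected total number of evaluations is
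\begin{equation}\label{eq:cost}
O\bigl((1+N^{1-\alpha\rho}(\log n)^2)\log(n/\varepsilon)\bigr).
\end{equation}
This is always $O(n^{1/(2\alpha+1)}\log(n/\varepsilon))$, and it is $O(\log(n/\varepsilon))$ if $\alpha\rho>1$. An exponentially small lower limit for $\varepsilon$ is also present in \citep{NW,BN,Alt}.

\begin{cor}
In the setting of Theorem~\ref{thm:main}(i), $\mathbf E\norm{\vartheta_k-\theta_0}^2\le C\delta^{2\alpha/(\alpha+\kappa)}$. If $\vartheta_k^1,\dots,\vartheta_k^L$ come from independent chains and $\varphi$ is a $1$-Lipschitz map from $\R^p$ into a Euclidean space, such as the identity, then
\[
\mathbf E\Bigl\lVert\frac1L\sum_{i=1}^L\varphi(\vartheta_k^i)-\int\varphi(\theta)\pi(\theta|Z^{(n)})d\theta\Bigr\rVert^2\le\varepsilon^2+\frac{C\delta^{2\alpha/(\alpha+\kappa)}}L .
\]
\end{cor}

\begin{proof}
Theorem~\ref{thm:init}, \eqref{eq:T} and \eqref{eq:moment} give $\mathbf E|\vartheta_k-\theta_0|_\delta^2\le C\delta^2$, and Lemma~\ref{lem:interp} yields the first claim. This also bounds the variance of $\varphi(\vartheta_k)$, and its bias is at most $W_2(\cL(\vartheta_k),\post)$.
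\end{proof}

\subsection{A lower bound below the threshold}

The algorithm above accesses the model only by evaluating the log-likelihood and its derivatives, and its guarantees are uniform over all models with the same constants. No result of this kind holds for $\alpha<\kappa+s$.

\begin{thm}\label{thm:lower}
Let $\alpha>1/2$ and $0\le s<\alpha<\kappa+s$. There are $\beta\in[s,\alpha)$, $c>0$ and, for each large $n$, a parameter $\theta_0$ and a family of models indexed by $v$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Assumptions \ref{A1}--\ref{A4} hold with $p=\lceil N\rceil$, and with constants and a function $\iota$ that do not depend on $n$ or $v$.
\item Consider any randomised algorithm that is given the family, the data and $\theta_0$, and that learns about $v$ only through at most $\exp(n^c)$ adaptively chosen evaluations of $\ell(\theta,z)$ and its derivatives in $\theta$. Then for some $v$ its output $\vartheta$ satisfies
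\[
\E_{\theta_0}^n\TV(\cL(\vartheta),\post)\ge1-o(1),\qquad n\to\infty .
\]
\end{enumerate}
\end{thm}

The proof, in Section~\ref{sec:prooflower}, hides a small bump in the likelihood, a familiar device in oracle lower bounds (see for example \citep{Ma}). The point is that below the threshold the bump can carry the posterior without violating any assumption. The theorem makes no claim about a particular PDE model, or about the boundary case $\alpha=\kappa+s$.

\section{Applications}\label{sec:appl}

Throughout this section $\theta_0\in h^\alpha$ is fixed and Assumption~\ref{A4} is in force, for example with $p=\lceil N\rceil$. We identify $\theta$ with the function $\Phi(\theta)=\sum_k\theta_ke_k$, for an orthonormal system $(e_k)$. Unless stated otherwise, $(e_k)$ is the Dirichlet eigenbasis of the Laplacian on a smooth bounded domain in $\R^d$, as in \citep{Alt}. Then $\norm{\Phi(h)}_{H^t}\le C\norm h_{t/d}$ for $t\ge0$, so $\alpha d$ is the Sobolev regularity of the truth. Also $\Phi(h)$ vanishes on the boundary for $h\in h^{1/d}$, and
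\begin{equation}\label{eq:sup}
\norm{\Phi(h)}_{L^\infty}\le C_t\norm h_t,\qquad t>1/2 .
\end{equation}
Replacing the weights $k$ in $\norm\cdot_t$ and in the prior by any comparable sequence changes only the constants in our results.

\subsection{Nonparametric regression}\label{sec:reg}

Let $Z=(Y,X)$, where $X$ has law $P_X$ on $\X$. Given $X$, let $Y\in\R^{d_Y}$ follow a minimal exponential family with density $\exp(y^\top\eta-A(\eta))$ and open natural parameter space, at the parameter
\[
\eta=b(\G(\theta)(X)).
\]
Here $\G$ is the forward map, and $b$ is an injective $C^3$ map from $\R^{d_Y}$ into the natural parameter space with invertible Jacobian. For scalar responses with link function $g$, $b=(A')^{-1}\circ g^{-1}$. This covers Gaussian, Poisson, logistic and probit regression. In the next assumption, $L^2$ and $L^4$ refer to $P_X$, and $L^\infty$ is the space of bounded measurable functions.

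\begin{assG}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\G:h^\beta\to L^\infty$ is $C^3$, and $\G$ and its first three derivatives are bounded on bounded sets.
\item Uniformly for $\theta$ in bounded subsets of $h^\beta$,
\[
\norm{D\G(\theta)h}_{L^2}\le C\norm h,\qquad\norm{D\G(\theta)h}_{L^4}^2+\norm{D^2\G(\theta)[h,h]}_{L^2}\le C\norm h\norm h_s .
\]
\item There are $t\in[0,\alpha]$ and $\zeta\in[0,1)$ such that $\norm h\le C\norm{D\G(\theta_0)h}_{L^2}^{1-\zeta}\norm h_t^\zeta$ for $h\in h^\alpha$.
\item $\G(\theta)\ne\G(\theta_0)$ in $L^2$ for all $\theta\in h^\alpha\setminus\{\theta_0\}$.
\end{enumerate}
\end{assG}

\begin{prop}\label{prop:reg}
Assumption G implies Assumptions \ref{A1}--\ref{A3} with $\kappa=t\zeta/(1-\zeta)$.
\end{prop}

\begin{proof}
We have $\ell(\theta)=\psi(Y,\G(\theta)(X))$ with $\psi(y,u)=y^\top b(u)-A(b(u))$. For $\norm\theta_\beta\le M$, the values of $\G(\theta)$ lie in a fixed compact set. On this set the first three derivatives of $\psi$ in $u$ are bounded by $C(1+|y|)$. Also $\E_\theta[e^{c|Y|}|X]\le C$, because the natural parameter stays in a compact subset of its open domain. The chain rule gives Assumption~\ref{A1}(i) with $W_M=C(1+|Y|)$ and $C_M$ large. It also gives
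\[
|D\ell(\theta)h|\le W_M|D\G(\theta)h|,\qquad|D^2\ell(\theta)[h,h]|\le W_M\bigl(|D\G(\theta)h|^2+|D^2\G(\theta)[h,h]|\bigr),
\]
where the derivatives of $\G$ are evaluated at $X$. Assumption~\ref{A1}(ii) follows by conditioning on $X$.

The score at $\theta_0$ is $(Y-\nabla A(\eta))^\top b'(\G(\theta_0))D\G(\theta_0)h$, and $Y$ has conditional covariance $\nabla^2A(\eta)\succeq cI$. Hence $\norm h_I\ge c\norm{D\G(\theta_0)h}_{L^2}$. Inserting $\norm h_t\le\norm h^{1-t/\alpha}\norm h_\alpha^{t/\alpha}$ into G(iii) and solving for $\norm h$ proves Assumption~\ref{A2}. Finally, G(iv), minimality and the injectivity of $b$ give $\Pb_\theta\ne\Pb_{\theta_0}$ for $\theta\ne\theta_0$, and thus Assumption~\ref{A3}.
\end{proof}

\subsection{Generalised linear models and density estimation}

A GLM is the case $\G=\Phi$, with a design density bounded above and away from zero. For density estimation, let $\nu$ be a probability measure and $p_\theta=e^{\Phi(\theta)}/\int e^{\Phi(\theta)}d\nu$. In this case we take $(e_k)$ orthonormal in $L^2(\nu)$, orthogonal to the constants and satisfying \eqref{eq:sup}, for instance the non-constant trigonometric functions.

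\begin{thm}
In both models Theorem~\ref{thm:main} applies for every $\alpha>1/2$, with $\kappa=0$ and any $s=\beta\in(1/2,\alpha)$. For $\alpha>3/2$, $O(\log(n/\varepsilon))$ evaluations suffice.
\end{thm}

\begin{proof}
By \eqref{eq:sup}, $\norm{\Phi(h)}_{L^4}^2\le C\norm h\norm h_\beta$. For a GLM, Assumption G is then immediate, with $\zeta=0$. For densities, $D\ell(\theta)h=\Phi(h)-\E_\theta\Phi(h)$, and $-D^2\ell$, $-D^3\ell$ are the second and third cumulants of $\Phi(h)$. On bounded subsets of $h^\beta$ the densities are bounded above and away from zero, so Assumption~\ref{A1} holds with $W_M$ constant. As $\int\Phi(h)d\nu=0$, the model is identifiable and $\norm h_I^2=\operatorname{Var}_{\theta_0}\Phi(h)\ge c\norm h^2$. In both models $\alpha\rho=\alpha-\beta$, which exceeds $1$ for suitable $\beta$ if $\alpha>3/2$.
\end{proof}

The corresponding Theorems 3.7 and 3.9 of \citep{Alt} require $\alpha>1$.

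\subsection{Darcy's problem}

Let $\X\subset\R^d$, $d\le3$, be a smooth bounded domain, and let $P_X$ have a density bounded above and away from zero. Given $f_{\min}>0$ and smooth $g_1$ on $\bar\X$ and $g_2$ on $\partial\X$, put $f_\theta=f_{\min}+e^{\Phi(\theta)}$. Let $\G(\theta)=u$ solve
\[
\nabla\cdot(f_\theta\nabla u)=g_1\ \text{ in }\X,\qquad u=g_2\ \text{ on }\partial\X .
\]
We use the identifiability condition of \citep{Alt,Nickl}, but only at the truth: for $u_0=\G(\theta_0)$ and some $\mu>0$,
\begin{equation}\label{eq:darcycond}
\inf_\X\bigl(\tfrac12\Delta u_0+\mu|\nabla u_0|^2\bigr)>0 .
\end{equation}
By the equation for $u_0$, this holds whenever $g_1>0$ on $\bar\X$.

\begin{thm}\label{thm:darcy}
Let $\alpha d\ge4$ and assume \eqref{eq:darcycond}. For every noise model in Section~\ref{sec:reg} with scalar response, Theorem~\ref{thm:main} applies with
\[
s=\frac1d,\qquad\beta=\frac3d,\qquad\kappa=\frac{2j}{(j-1)d}\le\frac8{3d},\qquad j=\lfloor\alpha d\rfloor .
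\]
For $\alpha d\ge8$, $O(\log(n/\varepsilon))$ evaluations suffice.
\end{thm}

The proof is in Section~\ref{sec:proofdarcy}. Theorem 3.10 of \citep{Alt} assumes $\alpha d\ge21$, $p\le Cn^{1/(2\alpha+1+14/d)}$ and an initialiser. The posterior computation result of \citep{Wang} needs no initialiser, but it concerns Gaussian noise and polynomially small $\varepsilon$, and inherits the smoothness requirement of \citep{Nickl}. For point estimation alone, the non-Bayesian estimators of \citep{Wang} need only $\alpha d>1+d/2$ and have a better rate than the one in Theorem~\ref{thm:init}.

\subsection{The non-Abelian X-ray transform}

Let $\mathbb D$ be the closed unit disc and $\Psi:\mathbb D\to\mathfrak{so}(q)$ a continuous field of skew-symmetric matrices. For a chord $\sigma:[0,\tau]\to\mathbb D$ of unit speed, the scattering datum is $C_\Psi(\sigma)=V(0)$, where $\dot V+\Psi(\sigma(t))V=0$ and $V(\tau)=I$. Let $P_X$ be the uniform distribution on chords in fan-beam coordinates. We observe $\G(\theta)=C_{\Phi(\theta)}$ with standard Gaussian noise in each entry, as in \citep{MNP,BN}. The basis is obtained by using, in each coordinate of $\mathfrak{so}(q)$, either the Dirichlet eigenfunctions or, as in \citep{BN}, the Zernike polynomials ordered by degree.

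\begin{thm}\label{thm:xray}
Theorem~\ref{thm:main} applies to this model if $\alpha>3/2$ for the Dirichlet basis, and if $\alpha>11/4$ for the Zernike basis.
\end{thm}

The proof is in Section~\ref{sec:proofxray}. Together with Theorem~\ref{thm:init}, this provides the polynomial time initialiser asked for in \citep{BN}. No condition on the size or the support of $\Phi(\theta_0)$ is needed.

\section{Remaining proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:event}}\label{sec:proofevent}

Write $\E_0=\E_{\theta_0}$ and $P_nf=n^{-1}\sum_if(Z_i)$. We begin with two lemmas, in which $M\ge c_0$ is fixed and constants may depend on $M$.

\begin{lem}\label{lem:pop}
Let $\theta,\theta',h\in h^\alpha$ with $\norm\theta_\beta,\norm{\theta'}_\beta\le M$, and put $g=\theta-\theta_0$.
\begin{enumerate}[label=(\roman*)]
\item $|d_H(\theta)-d_H(\theta')|\le C\norm{\theta-\theta'}$. Both $\E_0(\ell(\theta_0)-\ell(\theta))$ and $\E_0(\ell(\theta_0)-\ell(\theta))^2$ are at most $C\norm g^2$.
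\item If $0<\lambda\le1$ and $w=\lambda^{\rho-1}|g|_\lambda\le1$, then $\bigl|\E_0D^2\ell(\theta)[h,h]+\norm h_I^2\bigr|\le Cw|h|_\lambda^2$.
\item If $\norm\theta_\alpha\le M$, then $\norm g_I\le Cd_H(\theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $t$ we have $p_{\theta+th}\le p_\theta\exp(|t|W_{M+1}\norm h_\beta)$. By Assumption~\ref{A1}(i) we may thus differentiate $\int p_\theta\,d\nu=1$ twice under the integral. This gives $\E_\theta D\ell(\theta)h=0$ and $-\E_\theta D^2\ell(\theta)[h,h]=\E_\theta(D\ell(\theta)h)^2$. Define
\[
S_\theta h=\sqrt{p_\theta}\,D\ell(\theta)h,\qquad R_\theta[h,h']=\sqrt{p_\theta}\,\bigl(D^2\ell(\theta)[h,h']+\tfrac12D\ell(\theta)h\,D\ell(\theta)h'\bigr).
\]
For each $z$, these are the first two derivatives of $2\sqrt{p_\theta}$. With $\norm\cdot_\nu$ the norm of $L^2(\nu)$, Assumption~\ref{A1}(ii) gives
\begin{equation}\label{eq:SR}
\norm{S_\theta h}_\nu\le C\norm h,\qquad\norm{R_\theta[h,h]}_\nu\le C\norm h\norm h_s .
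\end{equation}
Taylor's formula and Minkowski's inequality yield the Lipschitz bound in (i) and, since $\norm{S_{\theta_0}g}_\nu=\norm g_I$,
\begin{equation}\label{eq:taylor}
\bigl|2d_H(\theta)-\norm g_I\bigr|\le C\norm g\norm g_s .
\end{equation}
Next, $-\E_0D^2\ell(\theta)[h,h]=\norm{S_\theta h}_\nu^2+\int D^2\ell(\theta)[h,h](p_\theta-p_{\theta_0})d\nu$. Factorise $p_\theta-p_{\theta_0}$ as a difference of squares and apply the Cauchy--Schwarz inequality and Assumption~\ref{A1}(ii). This shows
\begin{equation}\label{eq:hessid}
\bigl|\E_0D^2\ell(\theta)[h,h]+\norm{S_\theta h}_\nu^2\bigr|\le Cd_H(\theta)\norm h\norm h_s .
\end{equation}
Along the segment $\theta_t=\theta_0+tg$ we have $d_H(\theta_t)\le C\norm g$ and $\norm g_s\le2M$, so $|\E_0D^2\ell(\theta_t)[g,g]|\le C\norm g^2$. A second order expansion gives the bound on the mean in (i). The second moment bound follows from $\ell(\theta)-\ell(\theta_0)=\int_0^1D\ell(\theta_t)g\,dt$.

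For (ii), combine \eqref{eq:SR}, Lemma~\ref{lem:interp} and polarisation to get $\norm{R_{\theta_t}[g,h]}_\nu\le C\lambda^{\rho-1}|g|_\lambda|h|_\lambda$. Integrating over $t$ gives $\norm{S_\theta h-S_{\theta_0}h}_\nu\le Cw|h|_\lambda$, and hence $\bigl|\norm{S_\theta h}_\nu^2-\norm h_I^2\bigr|\le Cw|h|_\lambda^2$. By \eqref{eq:taylor}, $d_H(\theta)\le C(1+w)|g|_\lambda$. So the right-hand side of \eqref{eq:hessid} is also at most $Cw|h|_\lambda^2$.

For (iii), put $t=\norm g_I\le C\norm g\le C$. If $0<t\le1$, then $|g|_t\le Ct$. Lemma~\ref{lem:interp} with $\lambda=t$ and \eqref{eq:taylor} give $|2d_H(\theta)-t|\le Ct^{1+\rho}$. Thus $t\le4d_H(\theta)$ if $t\le t_0$, for some constant $t_0>0$. If $t>t_0$, then $\norm g\ge t_0/C$, and Assumption~\ref{A3} bounds $d_H(\theta)$ below by a positive constant.
\end{proof}

\begin{lem}\label{lem:bern}
If $\E_0f^2\le\sigma^2$ and $|f|\le KW_M$, then for $t\ge1$, with probability at least $1-2e^{-t}$,
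\[
|P_nf-\E_0f|\le C\bigl(\sigma\sqrt{t/n}+Kt(\log n)/n\bigr).
\]
Moreover, $P_nW_M\le2C_M$ with probability at least $1-e^{-n}$.
\end{lem}

\begin{proof}
Let $L=4C_M\log n$. On $\{W_M>L\}$ we have $W_M^q\le q!(2C_M)^qn^{-2}e^{W_M/C_M}$. For integers $q\ge2$, therefore,
\[
\E_0|f|^q\le\sigma^2(KL)^{q-2}+2q!(2C_MK)^qn^{-2}\le\frac{q!}2\bigl(\sigma^2+16C_M^2K^2n^{-2}\bigr)(KL)^{q-2}.
\]
The first claim is now Bernstein's inequality \citep[Theorem 2.10]{BLM}. The second follows from Markov's inequality, as $2^ne^{-2n}\le e^{-n}$.
\end{proof}

For any fixed $\theta$, $\E_0^ne^{(\ell_n(\theta)-\ell_n(\theta_0))/2}=(1-d_H(\theta)^2/2)^n$. Markov's inequality gives
\begin{equation}\label{eq:affinity}
\Pb_{\theta_0}^n\bigl(\ell_n(\theta)-\ell_n(\theta_0)\ge-nd_H(\theta)^2+2t\bigr)\le e^{-t}.
\end{equation}
The event $\cE$ is the intersection of the finitely many events introduced below, each of probability at least $1-Ce^{-N}$. We use that a subset of a ball of radius $M$ in a normed space of dimension $q$ contains an $\eta$-net of at most $(1+2M/\eta)^q$ points.

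\emph{Part (i).} Let $V=\R^p+\R\theta_0$, a space of dimension at most $CN$. By Lemma~\ref{lem:interp}, $w\le1$ implies $\norm\theta_\beta\le M_1$ for a constant $M_1\geq c_0$. Take a $1/n$-net of $\{\theta\in V:\norm\theta_\beta\le M_1\}$ for $\norm\cdot_\beta$, and a $1/4$-net of $\{h\in V:|h|_\delta=1\}$ for $|\cdot|_\delta$. There are at most $\exp(CN\log n)$ pairs of net points. For each pair, $f=D^2\ell(\theta)[h,h]$ satisfies the hypotheses of Lemma~\ref{lem:bern} with $\sigma=C\delta^{\rho-1}$ and $K=C\delta^{2\rho-2}$, by Lemma~\ref{lem:interp}. With $t$ a large multiple of $N\log n$, a union bound gives for all pairs
\[
|P_nf-\E_0f|\le C\bigl(\delta^\rho\sqrt{\log n}+\delta^{2\rho}(\log n)^2\bigr)\le C\delta^\rho\log n .
\]
The norm of a quadratic form is at most twice its maximum over a $1/4$-net of the sphere. By the bound on $D^3\ell$, moving $\theta$ to the nearest net point changes $P_nf-\E_0f$ by at most $Cn^{-1}\delta^{2\rho-2}(P_nW_{M_1}+\E_0W_{M_1})\le C\delta^{2\rho}$. Hence
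\[
|(P_n-\E_0)D^2\ell(\theta)[h,h]|\le C\delta^\rho(\log n)|h|_\delta^2,\qquad\theta,h\in V,\ \norm\theta_\beta\le M_1 .
\]
Since $|h|_\delta\le|h|_\lambda$ for $\lambda\ge\delta$, this and Lemma~\ref{lem:pop}(ii) prove (i) for all scales at once.

\emph{Part (ii).} For $|h|_\delta=1$ the function $f=D\ell(\theta_0)h$ is centred, with $\sigma=1$ and $K=C\delta^{\rho-1}$. Apply Lemma~\ref{lem:bern} on a $1/2$-net of the sphere in $V$, with $t$ a large multiple of $N$. We get $|P_nD\ell(\theta_0)h|\le C\delta|h|_\delta$ on $V$, and so $|DF_\delta(\theta_0)h|\le C\delta|h|_\delta$. By \eqref{eq:bias} and (i), $D^2F_\delta$ has norm at most $2$ on $(V,|\cdot|_\delta)$ along the segment from $\theta_0$ to $\theta_*$. Thus $|DF_\delta(\theta_*)h|\le C\delta|h|_\delta$. Replacing $F_\delta$ by $F_\lambda$ adds at most $\lambda^2c_0\norm h_\alpha\le c_0\lambda|h|_\lambda$.

\emph{Part (iii).} This is the usual argument for penalised likelihood on a finite set \citep{BC}. As $m\le\log n$, we have $|\Gamma_m|\le e^N$ and $\delta^2\log n\le\lambda_0^2$. Round the first $m$ coordinates of $\theta_*$ towards zero and discard the others. This gives $\theta^\circ\in\Gamma_m$ with $\norm{\theta^\circ}_\alpha\le c_0$ and $\norm{\theta^\circ-\theta_0}\le C\lambda_0$. Lemmas \ref{lem:pop}(i) and \ref{lem:bern}, with $t=N$, show $\ell_n(\theta_0)-\ell_n(\theta^\circ)\le Cn\lambda_0^2$. Apply \eqref{eq:affinity} with $t=2N$ to all points of $\Gamma_m$. Then
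\[
d_H(\theta^{(0)})^2-4\delta^2+\frac{\lambda_0^2}2\norm{\theta^{(0)}}_\alpha^2\le F_{\lambda_0}(\theta^{(0)})+\frac{\ell_n(\theta_0)}n\le F_{\lambda_0}(\theta^\circ)+\frac{\ell_n(\theta_0)}n\le C\lambda_0^2 .
\]
So $\norm{\theta^{(0)}}_\alpha\le C$ and $d_H(\theta^{(0)})\le C\lambda_0$, with $C$ independent of $m$. Lemma~\ref{lem:pop}(iii) and \eqref{eq:bias} give the claim.

\emph{Part (iv).} We follow the standard scheme for posterior contraction \citep{GvdV}. Let $\mathcal C$ be the cube in $\R^p$ with centre $\theta_*$ and side length $2\delta/\sqrt N$. For $\theta\in\mathcal C$, Assumption~\ref{A4} gives $\norm{\theta-\theta_0}\le C\delta$ and $\norm\theta_\alpha\le C$. Hence $|\theta-\theta_0|_\delta\le C\delta$ and $\norm{\theta-\theta_0}_\beta\le C\delta^\rho$. Since $N^p/p!\le e^N$,
\[
\Pi(\mathcal C)\ge e^{-CN}\prod_{k=1}^p\frac{2\delta k^\alpha}{\sqrt{2\pi}}=e^{-CN}\Bigl(\frac2\pi\Bigr)^{p/2}\Bigl(\frac{p!}{N^p}\Bigr)^\alpha\ge e^{-C'N}.
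\]
Let $f$ be the average of $\ell(\theta_0)-\ell(\theta)$ under $\Pi$ conditioned on $\mathcal C$. By Lemma~\ref{lem:pop}(i), $\E_0f\le C\delta^2$, and Lemma~\ref{lem:bern} applies with $\sigma=C\delta$, $K=C\delta^\rho$ and $t=N$. Thus $P_nf\le C\delta^2$, and Jensen's inequality gives
\begin{equation}\label{eq:evidence}
\int e^{\ell_n(\theta)-\ell_n(\theta_0)}d\Pi(\theta)\ge\Pi(\mathcal C)e^{-nP_nf}\ge e^{-C_2N}.
\end{equation}

Under the prior, $\xi=N\norm\theta_\alpha^2$ has a $\chi^2_p$ distribution, and $1+\norm\theta^2\le8e^{\xi/8}$. Therefore
\[
\E_0^n\int_{\norm\theta_\alpha>M}(1+\norm\theta^2)e^{\ell_n(\theta)-\ell_n(\theta_0)}d\Pi(\theta)\le8\cdot2^{p/2}e^{-NM^2/8}.
\]
Fix $M$ so large that the right-hand side is at most $e^{-(C_2+6)N}$. By Markov's inequality and \eqref{eq:evidence}, the region $\norm\theta_\alpha>M$ then contributes at most $e^{-5N}$ to the integral in (iv).

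Finally, apply \eqref{eq:affinity} on a $1/n$-net of $\{\theta\in\R^p:\norm\theta_\alpha\le M\}$ for $\norm\cdot_\beta$, with $t$ a large multiple of $N\log n$. Passing to the nearest net point changes $\ell_n$ by at most $P_nW_M\le C$, and $nd_H^2$ by at most $C$. So on this whole ball
\[
\ell_n(\theta)-\ell_n(\theta_0)\le-nd_H(\theta)^2+CN\log n .
\]
If in addition $|\theta-\theta_0|_\delta>(\delta\log n)/2$, then $\norm{\theta-\theta_0}_I\ge(\delta\log n)/3$. By Lemma~\ref{lem:pop}(iii), the right-hand side above is then at most $-cN(\log n)^2$. In view of \eqref{eq:evidence}, this region also contributes at most $e^{-5N}$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:prooflower}

\emph{Step 1: the models.} Since $s<\alpha<\kappa+s$, we can choose $\beta$ and $c'$ with
\[
\max\Bigl(\frac12,s,\frac{\alpha+s}3\Bigr)<\beta<\alpha,\qquad\frac\alpha{\alpha+\kappa}<c'<\frac\alpha{2\alpha-s}<1 .
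\]
Put $K=\lceil N^{c'}\rceil$, $a=K^{s-2\alpha}$ and $\tau^2=nK^{-2(\alpha+\kappa)}$. Then
\begin{equation}\label{eq:scales}
K=o(N),\qquad\tau^2=o(N),\qquad na^2/N\to\infty .
\end{equation}
Let $u(\theta)=(k^\alpha\theta_k)_{K<k\le2K}\in\R^K$, and let $\varphi(u)=\chi(8\norm u)$. Fix a unit vector $v_0\in\R^K$. Define $\theta_0$ by $u(\theta_0)=4v_0$, all other coordinates being zero. For each unit vector $v\in\R^K$ set
\[
f_v(\theta)=a\varphi(u(\theta)-4v_0)+a\varphi(u(\theta)-v),\qquad G_v(\theta)=\bigl(f_v(\theta),(k^{-\kappa}\theta_k)_{k\ge1}\bigr).
\]
One observation is $Z=G_v(\theta)+\xi$, where $\xi=(\xi_k)_{k\ge0}$ is a standard Gaussian sequence. As $\beta>1/2$, $Z$ takes values in $\R\times h^{-\beta}$. Relative to the law of $\xi$,
\[
\ell(\theta,z)=\langle z,G_v(\theta)\rangle-\norm{G_v(\theta)}^2/2 .
\]
The two bumps have disjoint supports and $f_v(\theta_0)=a$. In particular, the law of the data does not depend on $v$.

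\emph{Step 2: the assumptions.} We have $\norm{u(h)}\le(2K)^{\alpha-t}\norm h_t$ for $0\le t\le\alpha$. The first three derivatives of $\varphi$ are bounded in operator norm, uniformly in $K$. By the choice of $a$ and $\beta$,
\[
|Df_v(\theta)h|\le C\norm h,\qquad|D^2f_v(\theta)[h,h]|\le C\norm h\norm h_s,\qquad|D^3f_v(\theta)[h,h,h]|\le C\norm h_\beta^3 .
\]
So Assumption~\ref{A1}(i) holds with $W_M=C(1+|z_0|+\norm{(z_k)_{k\ge1}}_{-\beta})$. Under $\Pb_{\theta'}$, with $\xi'=\xi+G_v(\theta')-G_v(\theta)$,
\[
D\ell(\theta)h=\langle\xi',DG_v(\theta)h\rangle,\qquad D^2\ell(\theta)[h,h]=\xi_0'D^2f_v(\theta)[h,h]-\norm{DG_v(\theta)h}^2,
\]
which gives Assumption~\ref{A1}(ii). Moreover, $\norm h_I\ge\norm h_{-\kappa}$ and $d_H(\theta)^2\ge2-2\exp(-\norm{\theta-\theta_0}_{-\kappa}^2/8)$. Assumptions \ref{A2} and \ref{A3} follow from $\norm h\le\norm h_{-\kappa}^{\alpha/(\alpha+\kappa)}\norm h_\alpha^{\kappa/(\alpha+\kappa)}$. Assumption~\ref{A4} holds since $\norm{\theta_0}_\alpha=4$ and $2K\le p$. No constant depends on $n$ or $v$.

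\emph{Step 3: the posterior.} Write the mean of the observations as $\bar Z=G_v(\theta_0)+\bar\xi/\sqrt n$. With probability tending to one, $|\bar\xi_0|\le N^{1/4}$ and $\sum_{K<k\le2K}\bar\xi_k^2\le N$. We work on this event. The posterior factorises over $u=u(\theta)$ and the remaining coordinates. Relative to its prior $\Pi_u=N(0,I/N)$, the posterior density of $u$ is proportional to
\[
\exp\bigl(-n(\bar Z_0-f_v)^2/2+L(u)\bigr),\qquad L(u)=n\sum_{K<k\le2K}\bigl(\bar Z_kk^{-\kappa-\alpha}u_k-k^{-2(\kappa+\alpha)}u_k^2/2\bigr).
\]
By \eqref{eq:scales}, $|L(u)|\le\tau^2(4\norm u+\norm u^2/2)+\tau\sqrt N\norm u\le o(N)(1+\norm u^2)$. We compare the unnormalised masses of three regions.
\begin{itemize}
\item On $\{\norm{u-v}\le1/8\}$ we have $f_v=a$. By symmetry of the Gaussian law, this ball has prior mass at least $e^{-N/2}\Pi_u(\norm u\le1/8)\ge e^{-N/2}/2$. Its unnormalised mass is thus at least $e^{-N/2-o(N)}$.
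\item The ball $\{\norm{u-4v_0}\le1/4\}$ has prior mass at most $\Pi_u(\norm u\ge3)\le2^{K/2}e^{-9N/4}$. Its unnormalised mass is at most $e^{-9N/4+o(N)}$.
\item Outside both balls of radius $1/4$ we have $f_v=0$. The unnormalised mass there is at most $\exp(-n\bar Z_0^2/2+o(N))\le e^{-2N}$, by \eqref{eq:scales}.
\end{itemize}
Hence the posterior probability of $\mathcal S_v=\{\theta:\norm{u(\theta)-v}\le1/4\}$ tends to one, uniformly in $v$.

\emph{Step 4: the queries.} Draw $v$ uniformly from the sphere. For fixed $\theta$, the event $\theta\in\mathcal S_v$ forces $\langle v,u(\theta)/\norm{u(\theta)}\rangle\ge\sqrt{15}/4$. A cap $\{\langle v,e\rangle\ge t\}$ has measure at most $e^{-Kt^2/2}$ \citep[Lemma 2.2]{Ball}, so this event has probability at most $e^{-K/4}$.

Run the algorithm for at most $e^{K/8}$ queries, answering them with the second bump deleted from $f_v$. Its queries and its output are then independent of $v$. With probability at least $1-(e^{K/8}+1)e^{-K/4}$, none of them lies in $\mathcal S_v$. In that case all answers agree with those of the model $v$, so the actual run is the same. It follows that for some $v$ the output lies in $\mathcal S_v$ with probability $o(1)$. Together with Step 3 this proves (ii), for any $c<c'/(2\alpha+1)$. \qed

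\subsection{Proof of Theorem~\ref{thm:darcy}}\label{sec:proofdarcy}

We verify Assumption G. Write $L_fu=\nabla\cdot(f\nabla u)$, and let $L_f^{-1}$ be the inverse with zero boundary values. Uniformly over $f\ge f_{\min}$ in bounded subsets of $C^1(\bar\X)$, the energy estimate and elliptic regularity \citep[Theorems 8.12, 8.33 and 8.34]{GT} give
\begin{equation}\label{eq:elliptic}
\norm{L_f^{-1}\nabla\cdot F}_{H^1}\le C\norm F_{L^2},\qquad\norm{L_f^{-1}\phi}_{H^2}\le C\norm\phi_{L^2},\qquad\norm{u_f}_{C^1}\le C .
\end{equation}
Here $u_f=g_2+L_f^{-1}(g_1-L_fg_2)$, with $g_2$ extended smoothly to $\bar\X$. As $d\le3$, we have $H^1\subset L^6$, $H^2\subset C(\bar\X)$ and $H^3\subset C^1(\bar\X)$.

\emph{Assumption G(i).} The map $\theta\mapsto f_\theta$ is smooth from $h^{3/d}$ to $C^1(\bar\X)$. The map $f\mapsto L_f$ is bounded and linear from $C^1(\bar\X)$ to the operators $H^2\to L^2$, and inversion of operators is smooth. Thus $\G:h^{3/d}\to H^2$ is smooth, and by \eqref{eq:elliptic} its derivatives are bounded on bounded sets. With $f=f_\theta$, $u=u_f$ and $\phi=\Phi(h)$, differentiating the equation gives
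\[
w:=D\G(\theta)h=-L_f^{-1}\nabla\cdot(e^{\Phi(\theta)}\phi\nabla u),\qquad D^2\G(\theta)[h,h]=-L_f^{-1}\nabla\cdot\bigl(e^{\Phi(\theta)}\phi\,(2\nabla w+\phi\nabla u)\bigr).
\]

\emph{Assumption G(ii).} By \eqref{eq:elliptic}, $\norm w_{L^4}\le C\norm w_{H^1}\le C\norm h$. Since $L_f^{-1}$ is self-adjoint and $\norm{\nabla L_f^{-1}\psi}_{L^6}\le C\norm\psi_{L^2}$, duality gives $\norm{L_f^{-1}\nabla\cdot F}_{L^2}\le C\norm F_{L^{6/5}}$. H\"older's inequality then shows
\[
\norm{D^2\G(\theta)[h,h]}_{L^2}\le C\norm\phi_{L^3}(\norm{\nabla w}_{L^2}+\norm\phi_{L^2})\le C\norm h_{1/d}\norm h .
\]

\emph{Assumption G(iii).} Now let $f=f_{\theta_0}\in H^j$, where $j\ge4$. Multiplication by an element of $H^{j-1}$ is bounded on $H^i$ for $0\le i\le j-1$. If $v=L_f^{-1}\psi$, then $\Delta v=(\psi-\nabla f\cdot\nabla v)/f$. Repeated use of regularity for the Laplacian gives $\norm v_{H^{j+1}}\le C\norm\psi_{H^{j-1}}$. Hence $u_0\in H^{j+1}\subset C^2(\bar\X)$, and since $H^j$ is an algebra,
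\[
\norm w_{H^{j+1}}\le C\norm{e^{\Phi(\theta_0)}\phi\nabla u_0}_{H^j}\le C\norm h_{j/d}.
\]
We use a known weighted identity (see \citep{IK,Nickl}). For $\psi\in C^1(\bar\X)$ vanishing on the boundary, integration by parts gives
\[
\int_\X\nabla\cdot(\psi\nabla u_0)\,\psi e^{-2\mu u_0}=\int_\X\bigl(\tfrac12\Delta u_0+\mu|\nabla u_0|^2\bigr)\psi^2e^{-2\mu u_0}.
\]
By \eqref{eq:darcycond} this implies
\begin{equation}\label{eq:transport}
\norm\psi_{L^2}\le C\norm{\nabla\cdot(\psi\nabla u_0)}_{L^2}.
\end{equation}
Take $\psi=e^{\Phi(\theta_0)}\phi$ and interpolate between $L^2$ and $H^{j+1}$:
\[
\norm h\le C\norm{L_fw}_{L^2}\le C\norm w_{H^2}\le C\norm w_{L^2}^{(j-1)/(j+1)}\norm h_{j/d}^{2/(j+1)} .
\]
This is G(iii) with $t=j/d$ and $\zeta=2/(j+1)$, which gives the stated $\kappa$.

\emph{Assumption G(iv).} If $\G(\theta)=u_0$, then $\psi=f_\theta-f_{\theta_0}$ vanishes on the boundary and satisfies $\nabla\cdot(\psi\nabla u_0)=0$. By \eqref{eq:transport}, $\theta=\theta_0$.

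It remains to note that $\beta\le\kappa+s\le11/(3d)<\alpha$. Moreover,
\[
\alpha\rho\ge\frac{\alpha d}3\cdot\frac{\alpha d-11/3}{\alpha d+8/3},
\]
which exceeds $1$ for $\alpha d\ge8$. Conclude by Proposition~\ref{prop:reg} and \eqref{eq:cost}. \qed

\subsection{Proof of Theorem~\ref{thm:xray}}\label{sec:proofxray}

We first find $s$ and $\kappa$ with $\kappa+s<\alpha$ such that $\Phi$ is bounded as a map
\begin{equation}\label{eq:embed}
h^s\to C(\mathbb D),\qquad h^\kappa\to H^2,\qquad h^\alpha\to C^2(\mathbb D).
\end{equation}
For the Dirichlet basis and $\alpha>3/2$, the Sobolev embedding allows $\kappa=1$ and any $s\in(1/2,\alpha-1)$. For the Zernike basis, the polynomials of degree at most $L$ correspond to the first $\asymp L^2$ coordinates. They satisfy the classical Nikolskii and Markov inequalities on the disc,
\[
\norm P_{L^\infty}\le CL^{3/2}\norm P_{L^2},\qquad\norm{\nabla P}_{L^i}\le CL^2\norm P_{L^i},\quad i\in\{2,\infty\}.
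\]
Summing over dyadic blocks of degrees gives \eqref{eq:embed} for all $s>3/4$, $\kappa>2$ and $\alpha>11/4$. So again we can arrange $\kappa+s<\alpha$. We now verify Assumption G with $\beta=s$.

Let $\mathcal I\phi(\sigma)$ be the integral of $|\phi|$ over the chord $\sigma$. By variation of constants, $\Psi\mapsto C_\Psi$ is smooth for the supremum norms. Its $j$th derivative in the direction $\phi$ is, up to sign, $j!$ times a time-ordered integral of products of $j$ values of $\phi$ and orthogonal matrices. Hence
\[
|D^jC_\Psi[\phi,\dots,\phi]|\le C_j(\mathcal I\phi)^j,
\]
which proves G(i). We have $\norm{\mathcal I\phi}_{L^\infty}\le2\norm\phi_{L^\infty}$. The Cauchy--Schwarz inequality along each chord and Santal\'o's formula give $\norm{\mathcal I\phi}_{L^2}\le C\norm\phi_{L^2}$. For $\phi=\Phi(h)$ it follows that $\norm{(\mathcal I\phi)^2}_{L^2}\le C\norm h_s\norm h$, and G(ii) holds.

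Corollary 2.3 and Theorem 2.2 of \citep{MNP} show that for $\Psi,\Psi'$ in a bounded subset of $C^2(\mathbb D,\mathfrak{so}(q))$,
\[
\norm{\Psi-\Psi'}_{L^2}\le C\norm{C_\Psi-C_{\Psi'}}_{H^1},\qquad\norm{C_\Psi-C_{\Psi'}}_{H^2}\le C\norm{\Psi-\Psi'}_{H^2}.
\]
Interpolating $H^1$ between $L^2$ and $H^2$ and using \eqref{eq:embed}, we get on bounded subsets of $h^\alpha$
\[
\norm{\theta-\theta_0}\le C\norm{\G(\theta)-\G(\theta_0)}_{L^2}^{1/2}\norm{\theta-\theta_0}_\kappa^{1/2}.
\]
This gives G(iv). Putting $\theta=\theta_0+\eta h$, dividing by $\eta$ and letting $\eta\downarrow0$ gives G(iii) with $t=\kappa$ and $\zeta=1/2$. Proposition~\ref{prop:reg} completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{AS} G.~S. Alberti and M.~Santacesaria. Infinite-dimensional inverse problems with finite measurements. \emph{Arch. Ration. Mech. Anal.} 243, 2022.

\bibitem{Alt} R.~Altmeyer. Polynomial time guarantees for sampling based posterior inference in high-dimensional generalised linear models. arXiv:2208.13296.

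\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{Bak} A.~B. Bakushinskii. The problem of the convergence of the iteratively regularized Gauss--Newton method. \emph{Comput. Math. Math. Phys.} 32, 1992.

\bibitem{Ball} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}. Cambridge University Press, 1997.

\bibitem{BMNW} A.~S. Bandeira, A.~Maillard, R.~Nickl and S.~Wang. On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions. \emph{Phil. Trans. R. Soc. A} 381, 2023.

\bibitem{BC} A.~R. Barron and T.~M. Cover. Minimum complexity density estimation. \emph{IEEE Trans. Inform. Theory} 37, 1991.

\bibitem{BN} J.~Bohr and R.~Nickl. On log-concave approximations of high-dimensional posterior measures and stability properties in non-linear inverse problems. arXiv:2105.07835.

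\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{CN} A.~Castre and R.~Nickl. On gradient stability in nonlinear PDE models and inference in interacting particle systems. arXiv:2601.10326.

\bibitem{CCSW} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. \emph{Conference on Learning Theory}, 2022.

\bibitem{dHQS1} M.~V. de Hoop, L.~Qiu and O.~Scherzer. Local analysis of inverse problems: H\"older stability and iterative reconstruction. arXiv:1108.3570.

\bibitem{dHQS2} M.~V. de Hoop, L.~Qiu and O.~Scherzer. A convergence analysis of a multi-level projected steepest descent iteration for nonlinear inverse problems in Banach spaces subject to stability constraints. arXiv:1206.3706.

\bibitem{GvdV} S.~Ghosal and A.~van der Vaart. \emph{Fundamentals of Nonparametric Bayesian Inference}. Cambridge University Press, 2017.

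\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{IK} K.~Ito and K.~Kunisch. On the injectivity and linearization of the coefficient-to-solution mapping for elliptic boundary value problems. \emph{J. Math. Anal. Appl.} 188, 1994.

\bibitem{LST} Y.~T. Lee, R.~Shen and K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. \emph{Conference on Learning Theory}, 2021.

\bibitem{Ma} Y.-A. Ma, Y.~Chen, C.~Jin, N.~Flammarion and M.~I. Jordan. Sampling can be faster than optimization. \emph{Proc. Natl. Acad. Sci. USA} 116, 2019.

\bibitem{MNP} F.~Monard, R.~Nickl and G.~P. Paternain. Consistent inversion of noisy non-Abelian X-ray transforms. \emph{Comm. Pure Appl. Math.} 74, 2021. arXiv:1905.00860.

\bibitem{Nickl} R.~Nickl. \emph{Bayesian Non-linear Statistical Inverse Problems}. EMS Press, 2023.

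\bibitem{NW} R.~Nickl and S.~Wang. On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. \emph{J. Eur. Math. Soc.} 26, 2024. arXiv:2009.05298.

\bibitem{Ram} R.~Ramlau. TIGRA -- an iterative algorithm for regularizing nonlinear ill-posed problems. \emph{Inverse Problems} 19, 2003.

\bibitem{Spo} V.~Spokoiny. Dimension free nonasymptotic bounds on the accuracy of high-dimensional Laplace approximation. \emph{SIAM/ASA J. Uncertain. Quantif.} 11, 2023.

\bibitem{Vil} C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\bibitem{WCC} R.~Wang, X.~Chen and S.~Chewi. Sampling from constrained Gibbs measures: with applications to high-dimensional Bayesian inference. arXiv:2602.22369.

\bibitem{Wang} S.~Wang. Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. arXiv:2601.09007.

\end{thebibliography}

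\end{document}
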